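\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\N}{{\mathcal{N}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{claim}{Claim}

\title{Nonvanishing of the Morita classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Morita's conjecture that the class $\mu_k\in H_{4k}(Out(F_{2k+2});\Q)$ is nonzero for every $k\geq 1$. It is detected by a secondary Borel class, whose value on it is a rational multiple of $\zeta(2k+1)$.
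\end{abstract}

\maketitle

\section{Introduction}

Much of the known real cohomology of $GL(n,\Z)$ has one of two sources. One is the theory of Eisenstein series, which are sums over simplices of the Tits building. The other is the algebra of invariant differential forms on the space $P_n$ of positive definite symmetric matrices $Q$. Borel \cite{Bor} showed that the forms
$$\omega_k=\tr\bigl((Q^{-1}dQ)^{4k+1}\bigr),\qquad k\geq 1,$$
freely generate the stable cohomology. For the automorphism group of a free group this second source yields nothing. Igusa \cite{Igu} proved that the Borel classes pull back to zero, and in fact there is no stable rational homology at all:

\begin{theorem*}[Galatius \cite{Gal}]
If $i>0$ and $N$ is sufficiently large in terms of $i$, then $H_i(Aut(F_N);\Q)=0$.
\end{theorem*}

The building does have a counterpart. Hatcher and Vogtmann \cite{HV} showed that the complex of free factors of $F_n$ is spherical and maps onto the building. They asked how it is related to the duality theorem of Bestvina and Feighn \cite{BF}, which governs cohomology near the virtual cohomological dimension. For $Out(F_n)$ this dimension is $2n-3$.

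The best known candidates for nonzero homology lie in that range. Using Kontsevich's description of $H_*(Out(F_n);\Q)$ by symplectic derivations of free Lie algebras, Morita \cite{Mor} defined classes
$$\mu_k\in H_{4k}(Out(F_{n});\Q),\qquad n=2k+2,$$
and conjectured that none of them is zero. Conant, Hatcher, Kassabov and Vogtmann \cite{CHKV} found an elementary description, which we take as the definition. Give $F_n$ a basis $a,b,x_1,\dots,x_{2k}$. The $4k$ automorphisms
$$x_j\mapsto x_ja,\qquad x_j\mapsto bx_j,$$
each fixing the remaining basis elements, generate a subgroup $A\cong\Z^{4k}$ of $Aut(F_n)$. Let $\widetilde\mu_k\in H_{4k}(Aut(F_n);\Q)$ be its fundamental class. Up to a nonzero factor, $\mu_k$ is the image of $\widetilde\mu_k$.

\begin{theorem}\label{main}
The Morita class $\mu_k$ is nonzero for every $k\geq1$.
\end{theorem}

This was known for $k=1,2,3$, by calculations of Morita \cite{Mor}, Conant and Vogtmann \cite{CV1} and Gray \cite{Gra}. Machine computation of $H_*(Out(F_n);\Q)$ has now reached $n=8$ \cite{Bar,GVW}. For large $n$ the Euler characteristic shows that there is a great deal of homology \cite{BV}, but it says nothing about any particular class. Theorem~\ref{main} gives an explicit nonzero class in codimension one for each even $n\geq4$. By contrast, the codimension one rational cohomology of $SL(n,\Z)$ vanishes for $n\geq 3$ \cite{CP}.

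The group $A$ fixes the vertex $\langle a,b\rangle$ of the complex of free factors, and it maps isomorphically onto the unipotent radical of the stabilizer of the corresponding vertex of the building. This suggests detecting $\mu_k$ in $GL(n,\Z)$, by summing the volume forms of these radicals over all vertices of rank two. That cannot work as it stands, since $H_{4k}(GL(2k+2,\Z);\Q)=0$ for $k=1,2$ (see \cite{EGS}). The sum just fails to converge absolutely, and after regularization it is not closed. Its differential, however, is an invariant form. By Galatius's theorem this form has a second primitive over $Aut(F_n)$, and we show that the two primitives disagree on $A$.

The idea that $\mu_k$ should be detected by comparing two reasons for the vanishing of a Borel class is due to Morita, Sakasai and Suzuki \cite{MSS}, who put it forward as a conjecture. The use of Eisenstein series to make invariant forms exact is also well established \cite{BiL,Fra,BCG}. What we add is a primitive adapted to $A$ and the evaluation of both primitives on it.

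Theorem~\ref{main} is proved in Sections 2 and 3. In Section~4 we construct the dual cohomology class and compute its value on $\widetilde\mu_k$. In Section~5 we apply the method to double covers, and show that the class found by Bartholdi \cite{Bar} in $H_8(Out(F_7);\Q)$ is also carried by an abelian subgroup.

\section{Twists}

Homology has rational coefficients unless others are indicated.

Let $Y$ be a finite connected graph containing disjoint oriented circles $c_1,\dots,c_r$. Choose a basepoint $p$ in the interior of an edge outside the circles, and any identification of $\pi_1(Y,p)$ with $F_n$. A {\it leg} is a half-edge which is attached to one of the circles but is not contained in it. Direct a leg $h$ toward its vertex, and let $c$ be its circle, read from that vertex. The {\it twist} of $h$ is the homotopy equivalence $h\mapsto hc$ which is the identity outside a short segment of $h$ missing $p$.

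Twists commute. Rotating a circle through a full turn shows that the product of the twists of all its legs is homotopic to the identity. So if $A_i$ is the free abelian group on the legs of $c_i$ modulo their sum, we have a homomorphism
$$A_Y=A_1\oplus\dots\oplus A_r\longrightarrow Aut(F_n).$$

Our two main examples are obtained by attaching a loop at each vertex of a graph $G$ and taking these loops as the circles. In the first, $G=\Theta_k$ has two vertices joined by $2k+1$ edges. The twists of the legs on the edges not containing $p$ form a basis of $A_Y$, and $A_Y$ is the group $A$ of the introduction. In the second, $G$ is the complete graph $K_4$, so that $n=7$ and $A_Y\cong\Z^8$. In both cases it suffices to work in $Aut(F_n)$:

\begin{lemma}\label{out}
Let $G$ be $\Theta_k$ or $K_4$, and let $d$ be the rank of $A_Y$. If the fundamental class $[A_Y]$ has nonzero image in $H_d(Aut(F_n))$, then it has nonzero image in $H_d(Out(F_n))$.
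\end{lemma}

\begin{proof}
We first recall a decomposition of the cohomology of $Aut(F_n)$ from \cite{Kaw}. Let $H=H_1(F_n;\Q)$, and let $\pi\colon Aut(F_n)\to Out(F_n)$ be the projection. The determinant of the abelianized Fox Jacobian of an automorphism is a unit in the group ring of $H_1(F_n;\Z)$, so up to sign it is a group element. This defines a class $\varepsilon\in H^1(Aut(F_n);H)$. Conjugation by a basis element $x$ has determinant $x^{n-1}$, so $\varepsilon$ restricts on the inner automorphisms to $n-1$ times the abelianization map. The spectral sequence of $\pi$ has two rows and gives an exact sequence
$$H^d(Out(F_n))\to H^d(Aut(F_n))\to H^{d-1}(Out(F_n);H^*).$$
For $v\in H^{d-1}(Out(F_n);H^*)$ the second map sends $\pi^*v\cup\varepsilon$ to $\pm(n-1)v$. Hence every class in $H^d(Aut(F_n))$ has the form $\pi^*u+\pi^*v\cup\varepsilon$. It is enough to show that the second term vanishes on $[A_Y]$.

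For each vertex of $G$ there is a symmetry of odd order which fixes it and permutes its edges cyclically. Let $\Sigma$ be the finite group of symmetries of $Y$ generated by these rotations and by the reflections of the individual loops. It acts on $A_Y$ compatibly with conjugation in $Out(F_n)$, so it fixes the restriction of $v$ to $A_Y$. It also fixes $[A_Y]$, since the rotations have odd order and each $A_i$ has even rank. Therefore $x\mapsto\langle v\cup x,[A_Y]\rangle$ is a $\Sigma$-invariant functional on $H^1(A_Y;H)$.

Let $H'\subset H$ be spanned by the loops. Since $A_Y$ acts trivially on $H'$ and on $H/H'$, there is an exact sequence
$$\Hom(A_Y,H')\to H^1(A_Y;H)\to\Hom(A_Y,H/H').$$
The reflection of $c_i$ negates $A_i$ and $c_i$, and it fixes $H/H'$ and the other $A_j$ and $c_j$. So the right-hand term has no $\Sigma$-invariants, and an invariant of the left-hand term lies in $\bigoplus_i\Hom(A_i,\Q c_i)$. Its $i$th component is fixed by a cyclic permutation of the legs of $c_i$, hence is zero. Thus $H^1(A_Y;H)$ contains no trivial representation of $\Sigma$, and the functional is zero.
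\end{proof}

Now let $Y$ be arbitrary again. Put $V=H_1(Y;\R)=\R^n$, and let $W\subset V$ be spanned by the circles. The group $A_Y$ acts on $V$ through the vector group $U=\Hom(V/W,W)$, where $u\in U$ acts by $x\mapsto x+u(x)$.

Embed $Aut(F_n)$ in $Aut(F_{n+1})$ by adjoining a fixed generator $y$. Let $\N\subset GL(n+1,\R)$ be the unipotent group which preserves the flag $W\subset W\oplus\R y\subset V\oplus\R y$ and is trivial on its three successive quotients. Let $\Lambda$ be the preimage of $\N$ in $Aut(F_{n+1})$. It is known that $\widetilde\mu_k$ dies after one stabilization \cite{CV2,CHKV}. We need this to happen inside $\Lambda$.

\begin{lemma}\label{dies}
The map $H_d(A_Y)\to H_d(\Lambda)$ is zero for all $d>0$.
\end{lemma}

\begin{proof}
Make $p$ a vertex, collapse each circle to a point, and choose a maximal tree in the resulting graph. At each circle discard the leg by which the tree leads toward $p$. The remaining legs form a basis of $A_Y$. So $H_d(A_Y)$ is spanned by the fundamental classes of the subgroups $\Z^J$, where $J$ is a set of $d$ of these legs.

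Given $J$, choose $h\in J$ whose circle $c$ is closest to $p$ in the tree. Following the tree and the circles gives a path from $p$ to the vertex of $h$ which passes through no leg in $J$. The twists in $J$ fix this path, so we may realize $y$ as a new loop attached at the vertex of $h$. Consider the homotopy equivalences
$$\alpha\colon h\mapsto hy,\qquad \beta\colon y\mapsto yc.$$
They lie in $\Lambda$ and commute with the twists of the other legs in $J$, and $\alpha^{-1}\beta\alpha\beta^{-1}$ is the twist of $h$. Thus $\Z^J\to\Lambda$ factors through a product map $\Z\times\Z^{d-1}\to F_2\times\Z^{d-1}$ which sends the first generator to a commutator. This map kills the fundamental class, by the K\"unneth formula.
\end{proof}

Regard $P_n$ as the space of inner products on $V$, with $g\in GL(n,\R)$ acting by $(gQ)(x,x)=Q(g^{-1}x,g^{-1}x)$. A form on $P_n$ will be called {\it invariant} if it is preserved by all of $GL(n,\R)$. Such forms are closed, as on any symmetric space.

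Fix $d>0$. Choose $N$ larger than all the ranks to be considered, and so large that $Aut(F_N)$ has no homology in degrees $d$ and $d+1$. Let $E$ be a contractible complex on which $Aut(F_N)$ acts freely. Then
$$\M_n=(E\times P_n)/Aut(F_n)$$
is a classifying space for $Aut(F_n)$, and $Q\mapsto Q\oplus I$ defines a map $\M_n\to\M_N$. We compute homology using singular simplices whose second coordinate is smooth. A form on $P_n$ preserved by $GL(n,\Z)$ can be integrated over such simplices. It thus defines a real cochain on $\M_n$, and Stokes' theorem holds.

An invariant form on $P_n$ is the same as an alternating $O(n)$-invariant multilinear function of symmetric matrices. By the first fundamental theorem of invariant theory for $O(n)$, such a function is a linear combination of products of traces of products. The same expression makes sense for larger matrices, so every invariant form on $P_n$ extends to an invariant form on $P_N$. If its degree is $d+1$, the resulting cocycle on $\M_N$ is a coboundary, by the choice of $N$.

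\begin{definition}
A {\it stable primitive} of an invariant $(d+1)$-form $\Omega$ on $P_n$ is a real $d$-cochain $\tau$ on $\M_N$ whose coboundary is an invariant extension of $\Omega$. We also write $\tau$ for its pullback to $\M_n$.
\end{definition}

Next we choose cycles on which to evaluate $\tau$. Fix a complement $W'$ to $W$ in $V$ and inner products $q$ and $q'$ on $W$ and $W'$, and set
$$Q_t=tq\oplus t^{-1}q',\qquad t>0.$$
Given a homomorphism $\Z^d\to A_Y$, extend the action of $\Z^d$ on $V$ to a linear map $\R^d\to U$, and choose a $\Z^d$-equivariant map $e\colon\R^d\to E$. Let $T_t$ be the image in $\M_n$ of a fundamental cycle of $\R^d/\Z^d$ under $x\mapsto(e(x),xQ_t)$. For every $t$ this cycle represents the image of $[\Z^d]$ in $H_d(Aut(F_n))$.

\begin{theorem}\label{stable}
If $\tau$ is a stable primitive of an invariant $(d+1)$-form, then $\tau(T_t)\to0$ as $t\to0$.
\end{theorem}

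\begin{proof}
The space $(E\times\N)/\Lambda$ is a classifying space for $\Lambda$. By Lemma~\ref{dies}, the cycle in it defined by $x\mapsto(e(x),x)$ bounds a chain $D$, which does not depend on $t$. The orbit map $o_t\colon\N\to P_{n+1}$ of $Q_t\oplus1$ carries $D$ to a chain in $\M_{n+1}$ whose boundary is the image of $T_t$. So if $\Omega$ is the restriction of the invariant form $\delta\tau$ to $P_{n+1}$, then
$$\tau(T_t)=\int_D o_t^*\Omega .$$
The Lie algebra of $\N$ is spanned by maps $W'\to\R y$, $\R y\to W$ and $W'\to W$. With respect to $Q_t\oplus1$, any fixed map of one of these kinds has norm $O(t^{1/2})$. Hence the derivative of $o_t$ at the identity tends to zero, when measured in an invariant metric on $P_{n+1}$. The form $\Omega$ has constant norm and $o_t^*\Omega$ is left invariant, so $o_t^*\Omega\to0$ uniformly on compact sets.
\end{proof}

\section{Summands of rank two}

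In this section and the next, $n=2k+2$ and $d=4k=2n-4$. We will construct $d$-forms preserved by $GL(n,\Z)$ whose behavior on the Morita torus is the opposite of that in Theorem~\ref{stable}.

Let $v\in\bigwedge^2V$ be a nonzero decomposable bivector spanning a plane $L$. Its {\it height} is the function
$$h_v(Q)=|v|_Q\,(\det Q)^{-1/n}$$
on $P_n$. Choose a basis $e_1,\dots,e_n$ of $V$ of determinant $\pm1$ with $e_1\wedge e_2=v$. For $j\geq3$ write the $Q$-orthogonal projection of $e_j$ to $L$ as $u_{1j}e_1+u_{2j}e_2$, and define a closed $d$-form on $P_n$ by
$$\nu_v=\bigwedge_{j=3}^n du_{1j}\wedge du_{2j}.$$
A change of basis preserving $L$, with determinant $\lambda$ on $L$ and $\pm\lambda^{-1}$ on $V/L$, multiplies this expression by $\lambda^{-(n-2)}(\pm\lambda^{-1})^2=\lambda^{-n}$. So $\nu_v$ depends only on $v$, and
\begin{equation}\label{scale}
h_{\lambda v}=|\lambda|h_v,\qquad \nu_{\lambda v}=\lambda^{-n}\nu_v .
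\end{equation}
Both are unchanged by rescaling $Q$. If $\det g=\pm1$ then $g^*h_{gv}=h_v$ and $g^*\nu_{gv}=\nu_v$. Since $n$ is even, the forms
$$\theta_L=d\log h_v,\qquad \widehat\nu_L=h_v^{\,n}\nu_v$$
depend only on $L$. They vary smoothly as $L$ ranges over the Grassmannian $Gr$ of planes in $V$.

If $L$ is rational, we write $h_L$ and $\nu_L$ for $h_v$ and $\nu_v$, where $v$ is either generator of $\bigwedge^2(L\cap\Z^n)$. For $s>0$ put
$$\eta_s=\sum_L h_L^{-s}\nu_L=\sum_L h_L^{-n-s}\,\widehat\nu_L .$$
The sum is over the rational planes, or equivalently over the rank two summands of $\Z^n$.

Let $m_Q$ be the probability measure on $Gr$ preserved by the orthogonal group of $Q$. We need the following result on the distribution of rational planes. The count is due to Schmidt \cite{Sch1}; for equidistribution see \cite{Sch2,HK}.

\begin{theorem*}[Distribution of rational planes]
There is a constant $\kappa>0$ such that for every continuous function $f$ on $Gr$,
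$$\lim_{R\to\infty}R^{-n}\sum_{h_L(I)\leq R}f(L)=\frac{\kappa}{n}\int_{Gr} f\,dm_I .$$
\end{theorem*}

The ratio $h_L(I)/h_L(Q)$ extends to a smooth positive function on $Gr\times P_n$. So for $s>0$ the series $\eta_s$ and its derivatives converge absolutely and uniformly on compact sets, and $\eta_s$ is a smooth form preserved by $GL(n,\Z)$.

\begin{proposition}\label{limit}
As $s\to0$ the forms $s\eta_s$ and $d\eta_s$ converge uniformly on compact sets. Their limits are the invariant forms whose values at $Q$ are
$$\kappa\int_{Gr}\widehat\nu_L\,dm_Q(L)\qquad\text{and}\qquad \Omega=-\kappa\int_{Gr}\theta_L\wedge\widehat\nu_L\,dm_Q(L).$$
\end{proposition}

\begin{proof}
By partial summation, the positive measures $s\sum_Lh_L(I)^{-n-s}\delta_L$ on $Gr$ converge weakly to $\kappa m_I$. Their masses are bounded, so the convergence is uniform on compact families of continuous functions. It follows that if $\phi_L$ is a form depending continuously on $L\in Gr$, then
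$$s\sum_Lh_L(Q)^{-n-s}\phi_L\longrightarrow\kappa\int_{Gr}\phi_L\,\Bigl(\frac{h_L(I)}{h_L(Q)}\Bigr)^n dm_I(L)$$
uniformly for $Q$ in a compact set.

We check that the measure on the right is $m_Q$. The tangent space to $Gr$ at $L$ is $\Hom(L,V/L)$. A bivector $v$ spanning $L$ determines a density $\rho_v$ on this space, by means of a basis as above, and $\rho_{\lambda v}=|\lambda|^n\rho_v$. If $h_v(Q)=1$ then $\rho_v$ is the Riemannian density defined by $Q$. In general the Riemannian density is therefore $h_v(Q)^{-n}\rho_v$. The total Riemannian volume of $Gr$ is the same for all $Q$, so $dm_Q/dm_I=(h_v(I)/h_v(Q))^n$.

Now apply this to $s\eta_s$ and to
$$d\eta_s=-s\sum_Lh_L^{-n-s}\,\theta_L\wedge\widehat\nu_L .$$
The limits are preserved by scalars, and also by every $g$ of determinant $\pm1$, since $g_*m_Q=m_{gQ}$. So they are invariant.
\end{proof}

We now integrate $\eta_s$ over the cycles $T_t$ belonging to the group $A$. Here $W$ is spanned by $a$ and $b$. Take $W'$ to be spanned by the $x_j$, and take $q$ and $q'$ standard, so that $Q_1=I$. The group $A$ is the lattice of integer matrices $(u_{ij})$ in $U=\Hom(W',W)$. Orient $U$ by the volume form $du=\bigwedge_j du_{1j}\wedge du_{2j}$.

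\begin{proposition}\label{powers}
For $s>0$ there are numbers $\gamma_0(s)=1$, $\gamma_1(s)$ and $\gamma_2(s)$ such that for all $t>0$,
$$\int_{T_t}\eta_s=\sum_{j=0}^2\gamma_j(s)\,t^{\,j(n-j)+\epsilon_js},\qquad\text{where } \epsilon_j=j-2+\frac4n .$$
\end{proposition}

\begin{proof}
Define a function $f_v$ on $P_n$ by requiring that $h_v^{-s}\nu_v$ pull back to $f_v(uQ)\,du$ under each orbit map $u\mapsto uQ$. Then $f_{uv}(uQ)=f_v(Q)$ for $u\in U$, and
$$\int_{T_t}\eta_s=\sum_L\int_{U/A}f_L(uQ_t)\,du .$$
We group the terms of this absolutely convergent sum into $A$-orbits. We will show that the orbit of a plane $L$ with $\dim(L\cap W)=2-j$ contributes a constant multiple of $t^{\,j(n-j)+\epsilon_js}$.

Let $L_1$ be the projection of $L$ to $W'$, which has dimension $j$, and put $L'=(L\cap W)\oplus L_1$. Then $L=u_0L'$ for some $u_0\in U$. Let $v'$ be a bivector spanning $L'$ such that $u_0v'$ generates $\bigwedge^2(L\cap\Z^n)$. The planes $L$ and $L'$ have the same stabilizer in $U$, namely
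$$U_L=\{u\mid u(L_1)\subset L\cap W\}.$$
This is a rational subspace of codimension $j^2$, so $A_L=A\cap U_L$ is a lattice in it. Being unipotent, $U_L$ fixes $v'$. After unfolding and translating by $u_0$, the contribution of the orbit of $L$ becomes
\begin{equation}\label{orbit}
\int_{U/A_L}f_{v'}(uQ_t)\,du=\operatorname{vol}(U_L/A_L)\int_{U/U_L}f_{v'}(uQ_t)\,d\bar u .
\end{equation}

Let $g$ act by $t^{-(n-2)/n}$ on $W$ and by $t^{2/n}$ on $W'$. Then $\det g=1$, the inner product $gI$ is a multiple of $Q_t$, and
$$g^{-1}ug=tu\quad(u\in U),\qquad gv'=t^{\epsilon_j}v' .$$
Multiplication by $t$ on $U$ has Jacobian $t^d$, so $f_{gv}(gQ)=t^df_v(Q)$. Together with \eqref{scale} this gives
$$f_{v'}(uQ_t)=f_{v'}\bigl(g\,(tu)I\bigr)=t^{d}f_{g^{-1}v'}\bigl((tu)I\bigr)=t^{\,d+\epsilon_j(n+s)}f_{v'}\bigl((tu)I\bigr).$$
Changing variables in $U/U_L$ introduces a further factor $t^{-j^2}$. So \eqref{orbit} is homogeneous in $t$, of degree
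$$d+\epsilon_jn-j^2+\epsilon_js=j(n-j)+\epsilon_js .$$

The only plane with $j=0$ is $W$. We have $h_W(uI)=1$, and the $uI$-orthogonal projection of $W'$ to $W$ is $-u$. Since $d$ is even, $\nu_W$ pulls back to $du$. Hence $\gamma_0(s)=1$.
\end{proof}

\begin{corollary}\label{one}
Suppose that $J(t)=\lim_{s\to0}\int_{T_t}\eta_s$ exists for every $t>0$. Then $J(t)\to1$ as $t\to0$.
\end{corollary}

\begin{proof}
Taking $t=1$ and $t=2$ in Proposition~\ref{powers} gives two linear equations for $\gamma_1(s)$ and $\gamma_2(s)$. Their determinant tends to $2^{2n-4}-2^{n-1}$, which is nonzero since $n\geq4$. So $\gamma_1(s)$ and $\gamma_2(s)$ have finite limits $\gamma_1$ and $\gamma_2$, and $J(t)=1+\gamma_1t^{n-1}+\gamma_2t^{2n-4}$.
\end{proof}

The main theorem follows by comparing this with Theorem~\ref{stable}.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma~\ref{out} it suffices to show that $\widetilde\mu_k\neq0$. Suppose that $\widetilde\mu_k=0$. Then for each $t$ there is a chain $C_t$ in $\M_n$ with $\partial C_t=T_t$. Let $\tau$ be a stable primitive of the invariant form $\Omega$ of Proposition~\ref{limit}. Since $C_t$ is a finite chain,
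$$\lim_{s\to0}\int_{T_t}\eta_s=\lim_{s\to0}\int_{C_t}d\eta_s=\int_{C_t}\Omega=\tau(T_t).$$
As $t\to0$, the left side tends to $1$ by Corollary~\ref{one}, and the right side tends to $0$ by Theorem~\ref{stable}. This is a contradiction.
\end{proof}

\section{The dual class}

The proof just given did not require us to identify $\Omega$. Doing so produces a secondary class of the kind predicted in \cite{MSS}. With $B_n$ denoting the Bernoulli number, set
$$z_k=\frac{12\,B_n\,(2n-2)!}{n!}\,\zeta(2k+1).$$
For example, $z_1=-12\,\zeta(3)$.

\begin{lemma}\label{average}
We have $\lim_{s\to0}s\eta_s=0$ and $\Omega=-\omega_k/z_k$.
\end{lemma}

\begin{proof}
By invariance we may work at $Q=I$. There $S=dQ$ is a symmetric matrix with anticommuting entries. Its positive even powers have trace zero, $S^2$ and $S^3$ are antisymmetric, and $S^4$ is symmetric.

Use an orthonormal basis whose first two vectors $u,w$ span $L$, and put $R=u^TS^2w$. Then
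$$\theta_L=\tfrac12(S_{11}+S_{22})-\tfrac1n\tr S,\qquad \widehat\nu_L=\frac{\sigma^{2k}}{(2k)!},\qquad\text{where }\ \sigma=\sum_{j\geq3}S_{1j}S_{2j}=R-(S_{11}-S_{22})S_{12}.$$
Let $\E$ denote the average over orthonormal pairs $u,w$. We have $\sigma^{2k}=R^{2k}-2k(S_{11}-S_{22})S_{12}R^{2k-1}$, and interchanging $u$ and $w$ negates $R$. Therefore
\begin{align*}
\E[\sigma^{2k}]&=\E[R^{2k}]-4k\,\E[S_{11}S_{12}R^{2k-1}],\\
\E[\tfrac12(S_{11}+S_{22})\sigma^{2k}]&=\E[S_{11}R^{2k}]+2k\,\E[S_{11}S_{22}S_{12}R^{2k-1}].
\end{align*}

We use Wick's formula: the average over the unit sphere in $\R^m$ of a product of $2l$ linear forms is the sum over all pairings of the products of their inner products, divided by $m(m+2)\cdots(m+2l-2)$. First fix $u$ and average over $w\in u^\perp$. Write $b_j=u^TS^ju$, so that $S_{11}=b_1$ and $b_2=b_3=0$. We have $S_{12}=x\cdot w$ and $R=y\cdot w$, where $x=Su$ and $y=-S^2u$. These satisfy
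$$y\cdot u=y\cdot x=0,\qquad y\cdot y=-b_4,\qquad y^TSx=b_4 .$$
A pairing which joins $x$ to $y$ contributes nothing. So with $C=(2k-1)!!/\bigl((n-1)(n+1)\cdots(2n-5)\bigr)$, the averages over $w$ of $R^{2k}$, $S_{12}R^{2k-1}$ and $S_{22}S_{12}R^{2k-1}$ are respectively
$$C(-b_4)^k,\qquad 0,\qquad -\frac{2C}{2n-3}(-b_4)^k .$$
Since $2n-3-4k=1$, this gives
$$\E[\sigma^{2k}]=(-1)^kC\,\E[b_4^k],\qquad \E[\tfrac12(S_{11}+S_{22})\sigma^{2k}]=\frac{(-1)^kC}{2n-3}\,\E[b_1b_4^k].$$

Now average over $u$. Each pairing gives a product of traces, and $\tr S^{4j}=0$ for $j>0$. So $\E[b_4^k]=0$, which proves the first assertion by Proposition~\ref{limit}. In $\E[b_1b_4^k]$ only the $2^kk!$ pairings which form a single cycle survive, and the denominator is $n(n+2)\cdots(2n-2)$. We obtain
$$\E[\theta_L\wedge\widehat\nu_L]=(-1)^k\frac{(n-2)!}{(2n-2)!}\,\tr S^{4k+1}.$$
Finally, Schmidt's value \cite{Sch1} for the constant in the count of rational planes is
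$$\kappa=\frac{(2\pi)^{n-2}}{(n-2)!}\cdot\frac{\zeta(2)}{\zeta(n-1)\zeta(n)}=\frac{n(n-1)}{12\,|B_n|\,\zeta(n-1)} .$$
Since $B_n=(-1)^k|B_n|$, the second assertion follows.
\end{proof}

When $\eta_s$ is pulled back to $SL(n,\R)$, its coefficients in a left invariant coframe are $SO(n)$-finite Eisenstein series, induced from a character of a maximal parabolic subgroup. Such series continue meromorphically to all complex $s$, as families of smooth functions \cite{Lan,BeL}. By Lemma~\ref{average} there is no pole at $s=0$. Thus $\eta=\eta_0$ is a smooth form preserved by $GL(n,\Z)$. By the lemma and Corollary~\ref{one},
\begin{equation}\label{eta}
d\eta=-\omega_k/z_k,\qquad \lim_{t\to0}\int_{T_t}\eta=1 .
\end{equation}
From now on let $\tau$ be a cochain on $\M_N$ with $\delta\tau=\omega_k$. It is unique up to coboundaries, by the choice of $N$.

\begin{theorem}\label{dual}
The cochain $\tau+z_k\eta$ on $\M_n$ is a cocycle. Its class $\xi_k\in H^{4k}(Aut(F_{2k+2});\R)$ satisfies $\langle\xi_k,\widetilde\mu_k\rangle=z_k$.
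\end{theorem}

\begin{proof}
It is a cocycle by \eqref{eta}, so its value on $T_t$ does not depend on $t$. This value tends to $z_k$ as $t\to0$, by \eqref{eta} and Theorem~\ref{stable}.
\end{proof}

By the proof of Lemma~\ref{out}, the component of $\xi_k$ in $H^{4k}(Out(F_{2k+2});\R)$ takes the same value on the image of $\widetilde\mu_k$.

\section{The class in rank seven}

Bartholdi \cite{Bar} found by computer that $H_8(Out(F_7))\cong\Q$. Whether this class can be assembled from smaller pieces was left open in \cite{CHKV}. We show that it is one of the generalized Morita classes considered there.

\begin{theorem}\label{seven}
Let $Y$ be $K_4$ with a loop attached at each vertex. The fundamental class of $A_Y\cong\Z^8$ has nonzero image in $H_8(Out(F_7))$, and hence generates this group.
\end{theorem}

\begin{proof}
Let $\chi\colon F_7\to\{\pm1\}$ be a nontrivial character, $\Gamma_\chi$ its stabilizer in $Aut(F_7)$, and $\widetilde Y$ the associated double cover. The group $\Gamma_\chi$ acts on $\ker\chi\cong F_{13}$. It preserves the splitting
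$$H_1(\widetilde Y;\R)=V_+\oplus V_-$$
into eigenspaces of the deck transformation. Here $V_+\cong H_1(Y;\R)$, while $V_-$ is the twisted homology $H_1(Y;\R_\chi)$, which has dimension $6$ and contains an invariant lattice. Let $P_\pm$ be the space of inner products on $V_\pm$. The classifying space $(E\times P_+\times P_-)/\Gamma_\chi$ maps to $\M_7$, and also to $\M_{13}$ by orthogonal sum.

Take $k=2$ in Section~4, and let $\tau_7$ and $\tau_{13}$ be the two pullbacks of $\tau$ to this space. Since $\omega_2$ is additive under orthogonal sums, $\delta(\tau_{13}-\tau_7)$ is the form $\omega_2$ on $P_-$. Passing to dual inner products identifies $P_-$ with the space of inner products on $V_-^*$, and changes the sign of $\omega_2$. Let $\eta^*$ be the form on $P_-$ which corresponds to the form $\eta$ defined by the dual lattice. By \eqref{eta},
$$\tau_{13}-\tau_7-z_2\eta^*$$
is a cocycle. Call its class $\xi_\chi\in H^8(\Gamma_\chi;\R)$. The group $Aut(F_7)$ permutes the nontrivial characters transitively, so we may make this construction for one $\chi$ and transport it to the others. Let $\xi\in H^8(Aut(F_7);\R)$ be the transfer of $\xi_\chi$. The subgroup $A'=2A_Y$ fixes every $\chi$, so the double coset formula gives
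$$\langle\xi,[A']\rangle=\sum_{\chi\neq1}\langle\xi_\chi,[A']\rangle .$$
By Lemma~\ref{out} it suffices to show that exactly one term of this sum is nonzero.

Take the components of the preimages of the loops as the circles of $\widetilde Y$. They span a subspace $W_+\oplus W_-$ of $V_+\oplus V_-$. The square of a twist of $Y$ lifts to a product of twists of $\widetilde Y$, so $A'$ acts on $F_{13}$ through $A_{\widetilde Y}$. Choose families $Q_t^\pm$ in $P_\pm$ adapted to $W_\pm$ as in Section~2, and let $T_t$ be the resulting torus representing $[A']$. Theorem~\ref{stable}, applied to $Y$ and to $\widetilde Y$, shows that $\tau_7(T_t)$ and $\tau_{13}(T_t)$ tend to zero. Hence
$$\langle\xi_\chi,[A']\rangle=-z_2\lim_{t\to0}\int_{T_t}\eta^* .$$
If the linear map $\phi_\chi\colon A'\otimes\R\to\Hom(V_-/W_-,W_-)$ giving the action on $V_-$ is not injective, then $\eta^*$ pulls back to zero on the torus.

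\begin{claim}
There is exactly one $\chi$ for which $\phi_\chi$ is injective. For this $\chi$ we have $\dim W_-=4$, so that $\phi_\chi$ is an isomorphism.
\end{claim}

\begin{proof}
If $\chi=-1$ on some loop, then going twice around that loop gives the zero twisted chain, and the squares of its twists act trivially on $V_-$. So assume that $\chi$ is trivial on the four loops. Then $\dim W_-=4$, and $V_-/W_-=H_1(K_4;\R_\chi)$ has dimension $2$. The twist of a leg $h$ of $c_i$ sends a cycle $z$ to $z\pm z(h)c_i$, where $z(h)$ is the coefficient of the edge containing $h$. Thus $\phi_\chi$ is injective exactly when, at every vertex, the three functionals $z(h)$ span the dual of $H_1(K_4;\R_\chi)$.

There are seven nontrivial characters of $\pi_1(K_4)$. Six are obtained by giving a single edge the sign $-1$. The complement of that edge already carries a two-dimensional space of cycles, so every cycle vanishes on the edge. At its endpoints the functionals then span only a line.

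The seventh character gives every edge the sign $-1$. Its cycles are the weightings of the edges with sum zero at each vertex. These assign weights $w_1,w_2,w_3$ with $w_1+w_2+w_3=0$ to the three pairs of opposite edges. All three weights occur at every vertex, so $\phi_\chi$ is injective.
\end{proof}

For this $\chi$, the annihilator of $W_-$ is a rational plane in $V_-^*$. Choose a basis of the dual lattice whose first two vectors span this plane. Then $A'$ acts on $V_-^*$ as a subgroup of finite index in the lattice $A\subset U$ of Section~3, and we may take $Q_t^-$ dual to the family $Q_t$ used there. By \eqref{eta}, the integral $\int_{T_t}\eta^*$ tends to plus or minus this index. So $\langle\xi_\chi,[A']\rangle\neq0$.
\end{proof}

\end{document}
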